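\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\I}{\mathcal{I}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title{On the sharp maximum principle for the slope\\ and global existence for the Muskat problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the interface between two fluids of equal viscosity in a two dimensional porous medium, in the stable regime, and obtain three results. The first is a complete list of the intervals of slopes that the evolution preserves. In particular, the bound $\|\partial_xf\|_{L^\infty}\le M$ is propagated if and only if $M\le M_*=2.9845\ldots$, an explicit algebraic number. The second is global existence of classical solutions for Lipschitz data in this whole range and slightly beyond it, where the slope can grow. The third is global existence under the one-sided bound $\partial_xf_0\ge-\delta_0$, with $\delta_0>0$ universal and no restriction on the size of the Lipschitz norm. Earlier results in terms of the slope alone required the product of the steepest rise and the steepest descent to be less than $1$.
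\end{abstract}

{\bf Mathematics subject classification:} 35A01, 35B50, 35R35, 76S05

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the Muskat problem, two incompressible fluids that do not mix fill a porous medium and move according to Darcy's law, which in suitable units reads
$$
u=-\nabla P-(0,\rho).
$$
We work in the plane, with equal viscosities and no surface tension. The density $\rho$ equals $\rho^1$ above a graph $(x,f(x,t))$ and $\rho^2>\rho^1$ below it. After rescaling time so that $\rho^2-\rho^1=2\pi$, the graph evolves by \cite{CG07}
\begin{equation}\label{muskat}
f_t(x,t)=PV\int_\R\frac{(f_x(x,t)-f_x(x-\alpha,t))\,\alpha}{\alpha^2+(f(x,t)-f(x-\alpha,t))^2}\,d\alpha,\qquad f(x,0)=f_0(x).
\end{equation}
If $f$ is a solution, so are $-f$, $-f(-x,t)$ and $\lambda^{-1}f(\lambda x,\lambda t)$. The slope is therefore a critical quantity.

C\'ordoba and Gancedo proved local well-posedness in $H^3$ \cite{CG07}, and a maximum principle for slopes less than $1$ \cite{CG09}. Constantin, C\'ordoba, Gancedo and Strain \cite{CCGS} constructed global weak solutions when $\|f_0'\|_{L^\infty}<1$. They also obtained global strong solutions when $\|f_0\|_1=\int|\xi||\hat f_0|\,d\xi\le1/5$, a constant raised to $1/3$ in \cite{CCGRS}. Deng, Lei and Lin \cite{DLL} found global weak solutions for monotone data. Constantin, Gancedo, Shvydkoy and Vicol \cite{CGSV} showed that no singularity forms while the slope is bounded and uniformly continuous. The best global result we know in terms of the slope alone is due to Cameron \cite{Cam}. It gives a global classical solution for $f_0\in W^{1,\infty}(\R)$ with
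\begin{equation}\label{cameron}
(\sup f_0')\,(\sup(-f_0'))<1,
\end{equation}
and uniqueness if $f_0\in C^{1,\ep}$. Condition \eqref{cameron} makes the kernel in the equation for $f_x$ positive.

Global existence with large slopes is known when the $\dot H^{3/2}$ norm is small \cite{CL,AN}. Large critical data have been treated locally in time \cite{AN,CNX,CCHNX,AMW}. Some restriction is needed for a global result, since smooth graphs can turn over \cite{CCFGL}.

We prove the following three results.\\

1) In Section \ref{sec:max} we determine which bounds on the slope are propagated. Set $B(0)=\infty$ and
\begin{equation}\label{B}
B(\mu)=\min_{s>1/\mu}\Big(s+\frac{(s+\mu)(1+s^2)}{2(\mu s-1)}\Big),\qquad\mu>0.
\end{equation}
For $\mu,M\ge0$, the bound $-\mu\le f_x\le M$ is preserved by all $H^3$ solutions if and only if
\begin{equation}\label{adm}
M\le B(\mu)\quad\mbox{and}\quad\mu\le B(M).
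\end{equation}
For $\mu=M$ this means $M\le M_*=2.9845\ldots$, where $M_*^2$ is the largest root of
\begin{equation}\label{cubic}
17X^3-141X^2-93X+1=0.
\end{equation}
For $\mu=1$ it allows $M\le4+3\sqrt3$. For small $\mu$ it allows $M\le27/(8\mu^3)$, whereas \eqref{cameron} asks for $M<1/\mu$.\\

2) In Sections \ref{sec:curv} and \ref{sec:beyond} we prove global existence in the closed range \eqref{adm} and in a neighborhood of it. So the maximum principle fails strictly before global existence does.\\

3) In Section \ref{sec:onesided} we prove global existence when $f_0'$ is bounded below by a small universal negative constant, however large $\sup f_0'$ is.\\

These results are combined in Theorem \ref{thm:main}. There is a universal $\delta_0>0$ such that every $f_0\in W^{1,\infty}(\R)$ with
$$
-\mu-\delta_0\le f_0'\le M+\delta_0\quad\mbox{for some $\mu,M$ satisfying \eqref{adm}}
$$
has a global classical solution with $\|f_{xx}(t)\|_{L^\infty}\le K/t$. It is unique if $f_0'$ is uniformly continuous. Since $\|f_0'\|_{L^\infty}\le\|f_0\|_1$, the constants $1/5$ and $1$ of \cite{CCGS} can both be replaced by $M_*+\delta_0$.

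The starting point is that the slope of a chord cannot jump as one of its endpoints moves. Before it reaches the values where the kernel is negative, it must cross values where the kernel is positive. An integration by parts (Lemma \ref{lem:identity}) accounts for this exactly. For the curvature bound we use the modulus of continuity method of Kiselev, Nazarov and Volberg \cite{KNV}, in the time dependent form that Cameron \cite{Cam} introduced for \eqref{muskat}. To go past \eqref{adm}, we show that the slope can only grow in the presence of a sharp corner, and that corners are rounded before the growth adds up.

Several questions remain open. We do not find the optimal slope for global existence: it is finite by \cite{CCFGL}, and we show only that it exceeds $M_*$. The constant $\delta_0$ is not explicit. We do not prove that an arbitrary bound on the slope excludes singularities, as conjectured in \cite{CGSV}, nor uniqueness for general Lipschitz data.

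\section{Maximum principle for the slope}\label{sec:max}

By a \emph{strong solution} we mean a solution of \eqref{muskat} in $C([0,T];H^3(\R))$. We rely on two published facts.
\begin{itemize}
\item[(F1)] Each $f_0\in H^3$ has a unique maximal solution $f\in C([0,T^*);H^3)$ \cite{CG07}, and $\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty}$ \cite{CG09}.
\item[(F2)] If $f_x$ is bounded on $\R\times[0,T^*)$ and has a modulus of continuity in $x$ that is independent of $t$, then $T^*=\infty$ \cite[Theorem 1.2]{CGSV}.
\end{itemize}
Write $p=f_x$. For a bounded function $q$ let $\bar q_h(x)=\frac1h\int_0^hq(x+s)\,ds$, so that
\begin{equation}\label{mean}
h\,\partial_h\bar q_h(x)=q(x+h)-\bar q_h(x).
\end{equation}
Thus $\bar p_h(x)$ is the slope of the chord from $x$ to $x+h$. As $f$ is bounded, $\partial_h\arctan\bar p_h$ has integral zero, and \eqref{muskat} is equivalent to
\begin{equation}\label{feq}
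f_t=PV\int_\R\frac{\bar p_h-p}{1+\bar p_h^2}\,\frac{dh}{h}.
\end{equation}
Differentiating in $x$ with $x+h$ fixed gives, as in \cite{CG09,Cam},
\begin{equation}\label{peq}
p_t=-vp_x+I[p],\qquad v=PV\int_\R\frac{1}{1+\bar p_h^2}\,\frac{dh}h,
\end{equation}
where
$$
I[q](x)=PV\int_\R G(q(x),\bar q_h(x))\,\frac{dh}{h^2},\qquad G(a,s)=(s-a)\,k(a,s),\qquad k(a,s)=\frac{2(1+as)}{(1+s^2)^2}.
$$
Note that $I[-q]=-I[q]$ and that
\begin{equation}\label{two}
1+as\ge1-(s-a)^2/4.
\end{equation}
For a strong solution, $p(\cdot,t)\in C^{1,1/2}$, and $p$ is $C^1$ in $(x,t)$ with bounded derivatives. Moreover $p,p_x\to0$ as $|x|\to\infty$, uniformly in $t$. Unless stated otherwise, $c$ and $C$ are positive constants that depend only on a bound $L$ for the slopes involved.

Define
$$
Q(a,s,b)=(s-a)(1+s^2)+2(b-s)(1+as).
$$
We call $[a,b]$ \emph{$\ep$-admissible} if $Q(a,s,b)\ge-\ep$ and $Q(-b,-s,-a)\ge-\ep$ for all $s\in[a,b]$. We call it \emph{admissible} if this holds with $\ep=0$.

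\begin{thm}\label{thm:max}
Let $m\le0\le M$. If $[m,M]$ is admissible, every strong solution with $m\le f_0'\le M$ satisfies $m\le f_x\le M$ for as long as it exists. Otherwise there is $f_0\in C_c^\infty(\R)$ with $m\le f_0'\le M$ whose slope leaves $[m,M]$ immediately.
\end{thm}

We first describe the admissible intervals, and then prove the identity behind the theorem.

\subsection{Admissible intervals}

\begin{lemma}\label{lem:adm}
\begin{itemize}
\item[(i)] Subintervals of an $\ep$-admissible interval are $\ep$-admissible.
\item[(ii)] If $[m,M]\subset[-L,L]$ is admissible and $0\le\delta\le1$, then $[m-\delta,M+\delta]$ is $C\delta$-admissible.
\item[(iii)] If $ab\ge-1$, then $[a,b]$ is admissible. This is the case if $b-a\le2$.
\item[(iv)] For $\mu,M\ge0$, we have $Q(-\mu,s,M)\ge0$ on $[-\mu,M]$ if and only if $M\le B(\mu)$. Hence $[-\mu,M]$ is admissible if and only if \eqref{adm} holds.
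\end{itemize}
\end{lemma}

\begin{proof}
For fixed $s$, the function $Q$ is affine in $a$ and in $b$ separately, and it is nonnegative when $a=s\le b$ or $a\le s=b$. This gives (i). Part (ii) holds because $Q$ is locally Lipschitz. In (iii), all terms of $Q$ are nonnegative. For (iv), $Q(-\mu,s,M)$ can be negative only if $\mu s>1$. There it equals $2(\mu s-1)$ times the difference between the bracket in \eqref{B} and $M$. That difference is automatically positive when $s\ge M$.
\end{proof}

\begin{rem}\label{rem:B}
{\rm The function $B$ is continuous and strictly decreasing on $(0,\infty)$. The bracket in \eqref{B} exceeds each of $s$, $\frac{3s}2+\frac1{2s}$ and $\frac{s^3}{2(\mu s-1)}$. Therefore
$$
B(\mu)>\max\Big\{\frac1\mu,\ \sqrt3,\ \frac{27}{8\mu^3}\Big\}.
$$
Also $B(1)=4+3\sqrt3$, because $Q(-1,s,4+3\sqrt3)=(s-\sqrt3)^2(s+3+2\sqrt3)$. The interval $[-M,M]$ is admissible exactly when $M\le M_*$, where $B(M_*)=M_*$. At $M=M_*$ the cubic
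$$
Q(-M,s,M)=s^3+3Ms^2-(1+2M^2)s+3M
$$
has a double root. Its discriminant is $4(17M^6-141M^4-93M^2+1)$, and $M_*^2>3$. So $M_*^2$ is the largest root of \eqref{cubic}.}
\end{rem}

\subsection{An integration by parts}

Given $a<b$, define for $a\le s<b$
$$
W(s)=\frac{(s-a)^2}{(1+s^2)(b-s)}.
$$
Since $\partial_s\frac{(s-a)^2}{1+s^2}=G(a,s)$, we have
\begin{equation}\label{W}
W'(s)=\frac{G(a,s)+W(s)}{b-s}=\frac{(s-a)\,Q(a,s,b)}{(1+s^2)^2(b-s)^2}.
\end{equation}

\begin{lemma}\label{lem:identity}
Let $q$ be bounded and measurable on $(0,\infty)$, and write $\bar q_h=\bar q_h(0)$. Suppose that $q\le b$, that $\bar q_h\ge a$, and that $q(h)=a+O(h^{3/2})$ as $h\to0$. Then for all $H>0$
\begin{equation}\label{identity}
\int_0^HG(a,\bar q_h)\,\frac{dh}{h^2}=\frac{W(\bar q_H)}H+\int_0^HW'(\bar q_h)\,(b-q(h))\,\frac{dh}{h^2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\bar q_h<b$ for all $h$, and $W(\bar q_h)/h\to0$ as $h\to0$. By \eqref{mean} and \eqref{W},
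$$
h^2\frac{d}{dh}\frac{W(\bar q_h)}h=W'(\bar q_h)(q-\bar q_h)-W(\bar q_h)=G(a,\bar q_h)-W'(\bar q_h)(b-q).\qedhere
$$
\end{proof}

Suppose now that $[a,b]\subset[-L,L]$ is $\ep$-admissible. If $Q(a,s,b)<0$, then $1+as<0$, so $s-a>2$ by \eqref{two}. In addition $2(b-s)|1+as|>2$, so $b-s\ge c$. Hence
\begin{equation}\label{Wsign}
W'(s)\ge0\ \mbox{ if } s\le a+2,\qquad W'(s)\ge-C\ep\ \mbox{ for all } s\in[a,b).
\end{equation}
Let $q$ be as in the lemma, with $a\le q\le b$, and with $q\le a+2$ on $(0,r)$. Then $J=\int_0^\infty G(a,\bar q_h)h^{-2}dh$ satisfies
\begin{align}
J+\frac{C\ep}r&\ge\int_0^\infty (W'(\bar q_h))_+\,(b-q(h))\,\frac{dh}{h^2}\ge0,\label{J1}\\
J+\frac{C\ep}r&\ge\frac{W(\bar q_H)-C}{H}\qquad\mbox{for all }H>0.\label{J2}
\end{align}
For \eqref{J1} we let $H\to\infty$ in \eqref{identity}, and for \eqref{J2} we use $|G|\le C$ on $h>H$. Both estimates apply to either half-line issuing from a point where a function takes the value $a$. After a change of sign, they also apply at a point where it takes the value $b$.

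\subsection{Proof of Theorem \ref{thm:max}}

Let $[m,M]$ be admissible and put $\eta(t)=\max\{0,\ m-\inf p,\ \sup p-M\}$. This function is Lipschitz and $\eta(0)=0$. Let $t$ be a point of differentiability with $0<\eta(t)\le1$. By symmetry, assume that $p(x,t)=m-\eta(t)$ for some $x$. Then $p_x(x,t)=0$ and $\eta'(t)=-I[p](x)$. The interval $[m-\eta,M+\eta]$ is $C\eta$-admissible. So \eqref{J1}, with $r=2/\sup_{x,t}|p_x|$, gives $\eta'\le C\eta/r$. By Gronwall's inequality $\eta\equiv0$.

Now let $[m,M]$ fail to be admissible. By symmetry, assume that $Q(m,s,M)<0$ for some $s\in[m,M]$. Then $m<0<s<M$. Put $h_*=(M-m)/(M-s)$, take $R>h_*$, and let $q$ be the even function given for $h>0$ by
$$
q=m\ \mbox{on }(0,1),\quad q=M\ \mbox{on }(1,h_*),\quad q=s\ \mbox{on }(h_*,R),\quad q=m\ \mbox{on }(R,R+sR/|m|),
$$
and $q=0$ farther out. Then $\int q=0$, and $\bar q_h(0)=s$ for $h_*\le h\le R$. By \eqref{identity} with $[a,b]=[m,M]$,
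$$
\tfrac12I[q](0)=W'(s)(M-s)/h_*+O(1/R),
$$
which is negative for large $R$. Take for $f_0'$ a sufficiently fine mollification of $q$. Then $f_0\in C_c^\infty$, $f_0'=m$ near $0$, and $p_t(0,0)=I[f_0'](0)<0$. \qed

\section{A bound for the curvature}\label{sec:curv}

Here we bound the curvature assuming that the slope is bounded and that nearby slopes span an almost admissible interval.

\begin{thm}\label{thm:curv}
For $L,r_0>0$ there are $\ep_0=\ep_0(L)>0$ and $K=K(L,r_0)$ with the following property. Let $f$ be a strong solution on $[0,T]$ with $|p|\le L$. Assume that the interval with endpoints $p(x,t)$ and $p(y,t)$ is $\ep_0$-admissible whenever $|x-y|\le r_0t$. Then $\|f_{xx}(t)\|_{L^\infty}\le K/t$ on $(0,T]$.
\end{thm}

The proof takes three steps. We show that $I$ is strictly dissipative when it is evaluated at a maximum and at a minimum together. We then reduce the breakdown of a modulus of continuity to that situation. Finally we choose the modulus.

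\subsection{Dissipation at two points}

\begin{lemma}\label{lem:twopoint}
For $L,\sigma>0$ there are $\kappa,\ep_1>0$ with the following property. Let $[a,b]\subset[-L,L]$ be $\ep$-admissible, with $\ep\le\ep_1$ and $b-a\ge\sigma$. Let $q:\R\to[a,b]$ be measurable, with $q(x_0)=a$ and $q(x_1)=b$. Suppose that for $i=0,1$ the quantity $|q(x_i+h)-q(x_i)|$ is $O(|h|^{3/2})$, and is at most $2$ for $|h|\le r$. Then
$$
I[q](x_0)-I[q](x_1)\ge\frac{\kappa}{|x_1-x_0|}-\frac{C\ep}r.
$$
\end{lemma}

\begin{proof}
By scaling and translation, let $\{x_0,x_1\}=\{0,1\}$. The left side is a sum of four integrals $J$ over half-lines, and $J+C\ep/r\ge0$ for each of them. If the lemma is false, there are $a_n,b_n,q_n$ with $\ep_n\to0$ for which all four quantities $J+C\ep_n/r_n$ tend to zero. Along a subsequence, $a_n\to a$, $b_n\to b$ and $q_n\rightharpoonup q$ weakly$^*$. The interval $[a,b]$ is admissible and $b-a\ge\sigma$.

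For $z>x_0$, let $A(z)$ be the mean of $q$ on $(x_0,z)$. The means of $q_n$ converge pointwise to $A$, and $(W')_+\ge c(s-a)Q_+$. So \eqref{J1} gives in the limit
$$
(A(z)-a)\,Q(a,A(z),b)\,(b-q(z))=0\quad\mbox{for a.e. }z>x_0.
$$
The cubic $Q(a,\cdot,b)$ has finitely many zeros. By \eqref{mean}, $q=A$ almost everywhere on each level set of $A$. Thus for a.e.\ $z>x_0$ one of the following holds:
\begin{itemize}
\item $q(z)=b$;
\item $q(z)=a$, and $q=a$ a.e.\ on $(x_0,z)$;
\item $a<q(z)<b$ and $1+aq(z)<0$, so that $q(z)>0$.
\end{itemize}
In the same way, for a.e.\ $z>x_1$ one of the following holds:
\begin{itemize}
\item $q(z)=a$;
\item $q(z)=b$, and $q=b$ a.e.\ on $(x_1,z)$;
\item $a<q(z)<b$ and $q(z)<0$.
\end{itemize}
Consequently, for a.e.\ $z>1$, we have $q(z)\in\{a,b\}$ and $q=q(z)$ a.e.\ on $(1,z)$. So $q\equiv a$ or $q\equiv b$ on $(1,\infty)$. By symmetry assume the latter.

For $H\ge1$ we then have $H(b-\bar q_H(x_0))\le b-a$. Hence the term $W/H$ in \eqref{J2}, evaluated for $q_n$ at $x_0$, has lower limit at least $\sigma(1-1/H)^2/(1+L^2)$. But \eqref{J2} bounds this limit by $C/H$, which is impossible for large $H$.
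\end{proof}

\subsection{Touching a modulus of continuity}

The next lemma will be used for two different equations. Let $\mathcal A$ and $\Gamma$ be smooth functions with $\Gamma(s,s)=0$, and put
\begin{equation}\label{general}
\I[q](x)=PV\int_\R\Gamma(q(x),\bar q_h(x))\frac{dh}{h^2},\qquad \RR=\I[p]-p'\;PV\int_\R\mathcal A(\bar p_h)\frac{dh}h.
\end{equation}
Here $p\in C^{1,1/2}$, $|p|\le L$, and $p$ differs from a constant by the derivative of a bounded function. Let $\om\ge0$ be increasing and concave on $[0,\infty)$; we allow $\om(0)>0$. Suppose that
$$
p(x)-p(y)\le\om(|x-y|)\ \mbox{ for all }x,y,\qquad p(x_1)-p(x_0)=\om(\xi),\quad\xi=|x_1-x_0|>0.
$$
After a reflection, which commutes with $\RR$, we may assume that $x_1=x_0+\xi$. Then $\om$ is differentiable at $\xi$ and $p'(x_0)=p'(x_1)=\om'(\xi)$. Let $a=p(x_0)$, $b=p(x_1)$, and define
$$
q(z)=\begin{cases}p(z)-\om'(\xi)(z-x_i)&\mbox{if }|z-x_i|<\xi/2,\ i=0,1,\\ \max\{a,\min\{b,p(z)\}\}&\mbox{otherwise.}\end{cases}
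$$
Note that $q(x_i+h)-q(x_i)=O(|h|^{3/2})$.

\begin{lemma}\label{lem:touch}
We have $a\le q\le b$ and
\begin{equation}\label{qlow}
q(x_1+h)\ge a+\om'(\xi)(\xi-2|h|)\quad\mbox{for }|h|<\xi/2.
\end{equation}
Moreover, with $\Lambda_i=\int_{|h|<\xi/2}|\bar q_h(x_i)-q(x_i)|\,|h|^{-1}dh$ and $C=C(L,\mathcal A,\Gamma)$,
\begin{multline}\label{touch}
\RR(x_1)-\RR(x_0)\le\I[q](x_1)-\I[q](x_0)+C\om'(\xi)(1+\Lambda_0+\Lambda_1)\\
+C\int_\xi^\infty\min\{1,\om(\xi+h)-\om(\xi)\}\frac{dh}{h^2}.
\end{multline}
\end{lemma}

\begin{proof}
Write $\om'=\om'(\xi)$, and note that $\xi\om'\le\om(\xi)\le2L$. For $|h|<\xi/2$, concavity gives
$$
a+\om'(\xi-|h|)\le b-\om(|h|)\le p(x_1+h)\le a+\om(\xi+h)\le b+\om'h.
$$
This proves \eqref{qlow} and $q\le b$ near $x_1$. The argument near $x_0$ is symmetric.

Consider first $|h|<\xi/2$, where $\bar p_h(x_i)=\bar q_h(x_i)+\om'h/2$. Subtracting the constant $\mathcal A(p(x_i))$, we see that this range contributes at most $C(1+\Lambda_i)$ to the last integral in \eqref{general}. Also, at $x_i$,
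$$
\Gamma(p,\bar p_h)-\Gamma(q,\bar q_h)=\frac{\om'h}2\Big(\partial_2\Gamma(p,p)+O\big(|\bar q_h-q|+\om'|h|\big)\Big).
$$
The first term is odd in $h$ and drops out. The rest contributes at most $C\om'(1+\Lambda_i)$.

For $|h|\ge\xi/2$ we have $|\bar p_h(x_1)-\bar p_h(x_0)|\le2L\xi/|h|$. So on this range the two drift integrals differ by at most $C$. Finally, the inequalities $p(z)-b\le\om(|z-x_0|)-\om(\xi)$ and $a-p(z)\le\om(|z-x_1|)-\om(\xi)$ give, for all $h$,
$$
|p-q|(x_i+h)\le\min\{2L,\ \xi\om'+\om(\xi+|h|)-\om(\xi)\}.
$$
The right side increases with $|h|$, so it also bounds $|\bar p_h-\bar q_h|(x_i)$. Integrating against $h^{-2}$ over $|h|\ge\xi/2$ gives \eqref{touch}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:curv}}

Following \cite{KNV}, we take
$$
\om(\xi)=\xi-\xi^{4/3}\quad(\xi\le\xi_0),\qquad\om'(\xi)=\frac{\gamma}{\xi(1+\log(\xi/\xi_0))}\quad(\xi>\xi_0),
$$
with $\xi_0\le1/27$ and $\gamma\le\xi_0/2$ to be chosen. This function is concave and unbounded, and has a corner at $\xi_0$. Define $\xi_1$ by $\om(\xi_1)=2L+1$. We claim that for large $K$
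\begin{equation}\label{modulus}
p(x,t)-p(y,t)<\om(K|x-y|/t)\qquad\mbox{for }x\ne y,\ 0<t\le T.
\end{equation}
The theorem follows by letting $y\to x$.

The claim holds for small $t$, because $p$ is bounded and Lipschitz. Suppose that it fails, and let $t_1$ be the infimum of the times of failure. At $t_1$ the non-strict inequality holds. Since $p\in C^{1,1/2}$, $4/3<3/2$ and $p_x$ vanishes at infinity, this forces $\|p_x(t_1)\|_{L^\infty}<K/t_1$. So for $t$ near $t_1$, the pairs that violate \eqref{modulus} have $|x-y|$ bounded below. They also have $|x-y|\le\xi_1t/K$, and they stay in a compact set because $p$ vanishes at infinity. Hence equality holds at time $t_1$ for some pair of distinct points.

Rescale space by the factor $K/t_1$. We are then in the setting of Lemma \ref{lem:touch}, where $\RR$ is the right side of \eqref{peq}, $\xi\le\xi_1$ and $\xi\ne\xi_0$. If $K\ge\xi_1/r_0$, the interval $[a,b]$ is $\ep_0$-admissible. Because $t_1$ is the first time of equality,
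$$
K\big(\RR(x_1)-\RR(x_0)\big)\ge-\xi\om'(\xi)\ge-\min\{\xi,1\}.
$$
This is a contradiction for large $K$, once we prove that for some $\nu=\nu(L)>0$
\begin{equation}\label{goal}
\RR(x_1)-\RR(x_0)\le-\nu\min\{\xi,1\}.
\end{equation}
Below, $c$ and $C$ do not depend on $\xi_0$ or $\gamma$. We use repeatedly that $|p'|\le1$.

\medskip
\emph{The case $\xi<\xi_0$.} This part does not use admissibility, and it is close to the estimates in \cite{Cam}. From $|\bar p_h-\bar p_{-h}|\le|h|$ and $|\bar p_h(x_1)-\bar p_h(x_0)|\le\xi\min\{1,2L/|h|\}$ we get
$$
|v(x_1)-v(x_0)|\le C\xi\log(1/\xi).
$$
Put $e_i(h)=\bar p_h(x_i)-p(x_i)$ and $k_i(h)=k(p(x_i),\bar p_h(x_i))$. By \eqref{two}, $k_i\ge c$ for $|h|\le1$. Also $|k_i(h)-k_i(-h)|\le C|h|$ and $|k_1-k_0|\le C\xi$.

For $|h|\le\xi$, concavity gives $e_1\le\om'(\xi)h/2\le e_0$. Since $\om''\le-\frac49\xi^{-2/3}$ on $(0,\xi)$, we also have $e_1\le\om'(\xi)h/2-c\,\xi^{-2/3}h^2$ for $-\xi\le h<0$. Therefore
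$$
PV\int_{|h|\le\xi}(e_1k_1-e_0k_0)\frac{dh}{h^2}\le C\xi-c\,\xi^{1/3}.
$$
For $|h|>\xi$ we have $-2\xi\le e_1-e_0\le0$, and so
$$
e_1k_1-e_0k_0=(e_1-e_0)k_1+e_0(k_1-k_0)\le C\xi\min\{|h|,1\}.
$$
Altogether, $\RR(x_1)-\RR(x_0)\le C\xi\log(1/\xi)-c\,\xi^{1/3}$. We fix $\xi_0=\xi_0(L)$ so small that this is at most $-\xi$.

\medskip
\emph{The case $\xi>\xi_0$.} We use Lemma \ref{lem:touch}. Since $|q(x_i+h)-q(x_i)|\le\min\{2|h|,2L\}$ for $|h|<\xi/2$, we have $\Lambda_i\le C(1+\log(\xi/\xi_0))$. Also $\om(\xi+h)-\om(\xi)\le\gamma\log(1+h/\xi)$. So the error terms in \eqref{touch} are at most $C\gamma/\xi$. Lemma \ref{lem:twopoint}, with $\sigma=r=\xi_0/2$, then gives
$$
\RR(x_1)-\RR(x_0)\le-\frac{\kappa}{\xi}+\frac{C\gamma}\xi+\frac{C\ep_0}{\xi_0}.
$$
Choose $\gamma$ with $C\gamma\le\kappa/4$. This fixes $\xi_1$. Then choose $\ep_0\le\ep_1$ with $C\ep_0/\xi_0\le\kappa/(4\xi_1)$. We obtain \eqref{goal} with $\nu=\min\{1,\kappa/(2\xi_1)\}$. \qed

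\section{Global existence beyond the maximum principle}\label{sec:beyond}

\begin{thm}\label{thm:beyond}
For each $L$ there are $\delta_1\in(0,\frac12]$ and $K$ with the following property. Let $[m,M]\subset[-L,L]$ be admissible, with $m\le0\le M$, and let $0<\delta\le\delta_1$. If $f_0\in H^3(\R)$ and $m-\delta\le f_0'\le M+\delta$, then the strong solution is global and
$$
m-2\delta\le f_x\le M+2\delta,\qquad\|f_{xx}(t)\|_{L^\infty}\le K/t.
$$
\end{thm}

We first control the slopes of chords that are long compared with $t$. The curvature bound will then transfer this control to the tangents.

\subsection{Slopes of long chords}\label{sec:chords}

We begin with a reduction that is used again in Section \ref{sec:onesided}. Let $f$ be a strong solution on $[0,T]$ with $f_0'\ge a_0$, where $a_0<0$. Put $w=f-a_0x$. For a given $A>0$, we want to prove
\begin{equation}\label{chord}
\bar p_h(x,t)\ge a_0-\frac{At}{|h|}\qquad\mbox{for all $x$, $h\ne0$ and $t\le T$}.
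\end{equation}
If this fails, then $w(y,t)-w(x,t)+At$ has a negative infimum over $x\le y$ and $0\le t\le T$. The infimum is attained, since $w_x>0$ outside a compact set. At a minimum point we have $x<y$, $t>0$, and
\begin{equation}\label{minpoint}
p(x)=p(y)=a_0,\qquad w(z)\ge w(y)\ \mbox{ for }z\ge x,\qquad w(z)\le w(x)\ \mbox{ for }z\le y.
\end{equation}
Write $d(x,z)^2=(z-x)^2+(f(z)-f(x))^2$. By \eqref{feq},
$$
-A\ge w_t(y)-w_t(x)=\int_\R\K(z)\,dz,\qquad\K(z)=\frac{w(z)-w(y)}{d(y,z)^2}-\frac{w(z)-w(x)}{d(x,z)^2}.
$$
We have $\K\ge0$ on $(x,y)$, and the symmetry $f\mapsto-f(-x,t)$ exchanges the two remaining half-lines. So \eqref{chord} holds provided that \eqref{minpoint} implies
\begin{equation}\label{Kgoal}
\int_y^\infty\K(z)\,dz>-A/2.
\end{equation}
For $z>y$ we write $\zeta(z)=w(z)-w(y)\ge0$, and we set $l=y-x$.

\begin{lemma}\label{lem:chord}
In the setting of Theorem \ref{thm:beyond}, suppose that $m-2\delta\le p\le M+2\delta$ on $[0,T]$, with $\delta$ small. Then \eqref{chord} holds with $a_0=m-\delta$ and $A=C_1\delta$, where $C_1=C_1(L)$.
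\end{lemma}

\begin{proof}
Let $b=M+2\delta$, and let $W$ be the function associated with the $C\delta$-admissible interval $[a_0,b]$. For $x\le\theta\le y<z$ put
$$
s_\theta=s_\theta(z)=a_0+\frac{\zeta(z)}{z-\theta}.
$$
This is the mean over $(\theta,z)$ of the function equal to $a_0$ on $(\theta,y)$ and to $p$ on $(y,\infty)$.

Since $p\ge a_0-\delta$, we have $0\le w(x)-w(y)\le\delta l$. Lowering the point $(x,f(x))$ by this amount changes the second term of $\K$ by at most $C\delta l/(z-x)^2$. Hence
$$
\K(z)+\frac{C\delta l}{(z-x)^2}\ge\Big[\frac{\zeta}{(z-\theta)^2(1+s_\theta^2)}\Big]_{\theta=x}^{\theta=y}=\int_x^y\frac{G(a_0,s_\theta)}{(z-\theta)^2}\,d\theta.
$$
We integrate in $z$ and apply Lemma \ref{lem:identity} for each $\theta$. Since $\partial_\theta s_\theta=\zeta/(z-\theta)^2$, this gives
$$
\int_y^\infty\K\,dz+C\delta\ge\int_x^y\!\int_y^\infty\frac{W'(s_\theta)(b-p(z))}{(z-\theta)^2}\,dz\,d\theta=\int_y^\infty(b-p(z))\,\frac{W(s_y)-W(s_x)}{\zeta}\,dz.
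$$
The last integrand is understood to be zero where $\zeta=0$. Fubini's theorem applies because $s_\theta-a_0=O(z-y)$, so that by \eqref{Wsign} the integrands are nonnegative for $z$ near $y$.

Suppose that $s_x\le a_0+1$. We claim that $W(s_y)\ge W(s_x)$. If $s_y\le a_0+2$, this follows from \eqref{Wsign}. If not, we use in addition that $W'\ge c$ on $[a_0+1,a_0+2]$, which outweighs $W'\ge-C\delta$ when $\delta$ is small.

Suppose instead that $s_x>a_0+1$. Then $\zeta>z-x$, and $s_y-s_x=(s_y-a_0)\,l/(z-x)$. By \eqref{Wsign}, the last integrand is at least $-C\delta l/(z-x)^2$.

In all, $\int_y^\infty\K\ge-C\delta$, which is \eqref{Kgoal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:beyond}}

Put $a=m-2\delta$ and $b=M+2\delta$. For small $\delta$, the interval $[a,b]$ and its subintervals are $\ep_0(L+1)$-admissible. So Theorem \ref{thm:curv} gives $|p_x|\le K/t$ for as long as $a\le p\le b$. By (F2), it is enough to show that $p$ never reaches $a$ or $b$. If $b-a\le2$, this follows from Theorem \ref{thm:max} applied to $[m-\delta,M+\delta]$. So let $b-a>2$.

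Suppose that $p$ reaches $a$ or $b$. By symmetry and scaling, we may assume that this first happens at $t=1$, with $p(0,1)=a$. Then $I[p](0)=p_t(0,1)\le0$. At time $1$, let $\ell\in[1/K,\infty]$ be the distance from $0$ to the set $\{p\ge a+1\}$. For $|h|\le\ell$, \eqref{two} and \eqref{W} give $W'(\bar p_h)(b-p(h))\ge c(\bar p_h-a)$, where $\bar p_h=\bar p_h(0)$. So \eqref{J1}, with $r=\ell$, yields
\begin{equation}\label{S}
S:=\int_{|h|\le\ell}(\bar p_h-a)\,\frac{dh}{h^2}\le\frac{C\delta}\ell.
\end{equation}
If $\ell<\infty$, say $p(\ell)=a+1$. Then $p\ge a+\frac12$ on $[\ell-\frac1{2K},\ell]$, so $\bar p_h-a\ge\frac1{8K\ell}$ for $\ell-\frac1{4K}\le h\le\ell$. Thus $S\ge c\ell^{-3}$. In every case, \eqref{S} gives
$$
\ell\ge c\,\delta^{-1/2}\qquad\mbox{and}\qquad S\le C\delta^{3/2}.
$$
On the other hand, Lemma \ref{lem:chord} gives $\bar p_h-a\ge\delta/2$ for $|h|\ge2C_1$. For small $\delta$ we have $\ell\ge4C_1$, and so $S\ge c\,\delta$. The two bounds on $S$ are incompatible when $\delta$ is small. \qed

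\section{Global existence under a one-sided bound}\label{sec:onesided}

The constant $\delta_1$ in Theorem \ref{thm:beyond} depends on $L$. We now remove this dependence for almost monotone data.

\begin{thm}\label{thm:onesided}
There is a universal $\mu_0\in(0,\frac12]$ with the following property. If $f_0\in H^3(\R)$ and $f_0'\ge-\mu_0$, then the strong solution is global and
$$
-2\mu_0\le f_x\le\sup f_0',\qquad\|f_{xx}(t)\|_{L^\infty}\le K/t,
$$
where $K$ depends only on an upper bound for $f_0'$.
\end{thm}

In this section $c$ and $C$ are universal. The main step is to show that a descending part of the interface cannot lie next to an almost vertical one.

\subsection{Rounding of corners}

\begin{lemma}\label{lem:round}
There is a universal $\tau\in(0,\frac1{10})$ with the following property. Let $f$ be a strong solution on $[0,T]$ with $p\ge-\tau/16$. If $p(y,t)\le0$, then $p(x,t)\le2/\tau$ whenever $|x-y|\le\tau t/4$.
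\end{lemma}

\begin{proof}
\emph{Step 1: oblique coordinates.} We parametrize the interface by $X=x+f(x,t)$ and set
$$
\varrho(X,t)=\frac{\partial x}{\partial X}=\frac1{1+p}\in(0,1+\tau/8].
$$
Let $\Pi(a,s)=as+(1-a)(1-s)$, let $N(s)=\Pi(s,s)\ge\frac12$, and let
$$
F(a,s)=\frac{2(s-a)\,\Pi(a,s)}{N(s)^2}=\partial_s\frac{(s-a)^2}{N(s)}.
$$
The chord from $X$ to $X+h$ is the vector $h(\bar\varrho_h,1-\bar\varrho_h)$. Along the curves $\dot x=v$ we have $\dot X=f_t+(1+p)v$ and $\dot\varrho=-\varrho^2I[p]$. Changing variables in \eqref{feq} and \eqref{peq}, we find
$$
\dot X=PV\int_\R\frac{\varrho(X+h)}{N(\bar\varrho_h)}\,\frac{dh}h,\qquad\dot\varrho=PV\int_\R F(\varrho,\bar\varrho_h)\,\varrho(X+h)\,\frac{dh}{h^2}.
$$
We insert \eqref{mean} and integrate by parts, using that $\bar\varrho_h\to1$ as $|h|\to\infty$. The result is $\varrho_t=\RR$, in the notation \eqref{general}, with
$$
\mathcal A(s)=\frac s{N(s)},\qquad\Gamma(a,s)=sF(a,s)+\frac{(s-a)^2}{N(s)}.
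$$

We claim that, if $\tau$ is small, then for all $X,Y$ and $t>0$
\begin{equation}\label{roundclaim}
\varrho(X,t)-\varrho(Y,t)<1-\tau+\tau|X-Y|/t.
\end{equation}
This implies the lemma. Indeed, if $\varrho(Y,t)\ge1$, then $\varrho\ge\tau/2$ on $|X-Y|\le t/2$, and this arc covers the interval $|x-y|\le\tau t/4$.

\medskip
\emph{Step 2: the first time of equality.} Inequality \eqref{roundclaim} holds for small $t$, and $\varrho\to1$ at infinity. So if it fails, there is a first time $t$ at which equality holds, at two distinct points. By scaling and reflection we may take these to be $X_0$ and $X_1=X_0+1$, with values $a=\varrho(X_0)$ and $b=\varrho(X_1)$. With $\lambda=\tau/t$ we have
$$
b-a=1-\tau+\lambda,\qquad\lambda\le\tfrac98\tau,\qquad a\le\tfrac98\tau,\qquad\RR(X_1)-\RR(X_0)\ge-\tau/t^2\ge-2\lambda.
$$
Let $q$ be given by Lemma \ref{lem:touch} for $\om(\xi)=1-\tau+\lambda\xi$. Then
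\begin{equation}\label{round1}
\I[q](X_0)-\I[q](X_1)\le C\lambda\big(\log(1/\lambda)+\Lambda_0+\Lambda_1\big).
\end{equation}

\medskip
\emph{Step 3: the point $X_0$.} For $s\in[a,b]$ we have $\Gamma(a,s)\ge c(s-a)^2$. This is clear if $\Pi(a,s)\ge0$. Otherwise $s>1$, $s-a\ge\frac12$ and $\Pi(a,s)\ge-\tau/8$, so the second term of $\Gamma$ dominates. Hence, using the Cauchy--Schwarz inequality for $\Lambda_0$,
$$
\I[q](X_0)\ge cS_0,\qquad\Lambda_0\le1+S_0,\qquad\mbox{where }S_0=\int_\R(\bar q_h(X_0)-a)^2\,\frac{dh}{h^2}.
$$

\medskip
\emph{Step 4: the point $X_1$.} Write $\bar q_h=\bar q_h(X_1)$. Undoing the integration by parts,
$$
-\I[q](X_1)=\int_\R\frac{2(b-\bar q_h)\,\Pi(b,\bar q_h)}{N(\bar q_h)^2}\,q(X_1+h)\,\frac{dh}{h^2}.
$$
We have $\Pi(b,a)\ge\min\{0,1-b+a\}=\min\{0,\tau-\lambda\}\ge-\lambda/8$. Since $\partial_s\Pi(b,s)=2b-1\ge\frac12$, it follows that
$$
\Pi(b,s)\ge(s-a)/2-\lambda/8\qquad\mbox{for }s\ge a.
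$$
For $|h|\le\frac14$, \eqref{qlow} shows that $q(X_1+h)$ and $\bar q_h$ are at least $a+\lambda/2$. There $\Pi(b,\bar q_h)\ge(\bar q_h-a)/4$. Therefore
$$
-\I[q](X_1)\ge c\lambda S_1-C\lambda,\qquad\mbox{where }S_1=\int_{|h|\le1/4}(b-\bar q_h)(\bar q_h-a)\,\frac{dh}{h^2}.
$$
Splitting the integral $\Lambda_1$ at $|h|=\lambda^2$, we also get $\Lambda_1\le2\lambda S_1+C\log(1/\lambda)$. For small $\tau$, \eqref{round1} now becomes
\begin{equation}\label{round2}
S_0+\lambda S_1\le C\lambda\log(1/\lambda).
\end{equation}

\medskip
\emph{Step 5: conclusion.} Let $\ell=\lambda^{1/3}$. If $\bar q_\ell(X_1)\ge(a+b)/2$, then $\bar q_h(X_0)-a\ge\ell/12$ for $2\le h\le3$, and so $S_0\ge c\ell^2$. If not, then $\bar q_{h_*}(X_1)=(a+b)/2$ for some $h_*\in(0,\ell)$. By \eqref{mean}, $\bar q_h(X_1)$ stays within $(b-a)/4$ of this value for $\frac45h_*\le h\le h_*$, and so $S_1\ge c/\ell$. In both cases $S_0+\lambda S_1\ge c\lambda^{2/3}$. This contradicts \eqref{round2} when $\tau$ is small.
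\end{proof}

\subsection{Proof of Theorem \ref{thm:onesided}}

Write $\mu=\mu_0$, with $\mu\le\tau/32$ to be chosen. Consider an interval $[0,T]$ on which $p\ge-2\mu$.

We first prove \eqref{chord} with $a_0=-\mu$ and $A=C\mu^3$. Assume \eqref{minpoint} and let $z>y$. Since $w(x)\ge w(y)$,
$$
\K(z)\ge\zeta\,\frac{d(x,z)^2-d(y,z)^2}{d(x,z)^2\,d(y,z)^2}.
$$
From $-2\mu l\le f(y)-f(x)\le0$ and $f(z)-f(y)\le\zeta$ we get
$$
d(x,z)^2-d(y,z)^2\ge l\,(z-x-4\mu\zeta).
$$
So $\K(z)<0$ is possible only if $\zeta>(z-x)/(4\mu)$. In that case both distances are at least $\zeta/2$, and
$$
\K(z)\ge-64\mu l/\zeta^2\ge-C\mu^3l/(z-x)^2.
$$
Integrating gives \eqref{Kgoal}.

Next suppose that $p$ reaches $a=-2\mu$ for the first time. We may assume that this happens at $(0,1)$, so that $I[p](0)\le0$. By Lemma \ref{lem:round}, $\bar p_h\le2/\tau$ for $|h|\le\tau/4$, and there $G(a,\bar p_h)\ge c(\bar p_h-a)\ge0$. By \eqref{chord}, $\bar p_h-a\ge\mu/2$ for $|h|\ge\tau/8$, if $\mu$ is small. Finally, for $s\ge a$, the function $G(a,s)$ is negative only when $s>1/(2\mu)$, and there $G(a,s)\ge-C\mu/s^2\ge-C\mu^3$. Hence
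$$
I[p](0)\ge c\mu-C\mu^3,
$$
which is positive for small $\mu$. This contradiction shows that $p>-2\mu$ on $[0,T^*)$.

Let $b>0$ be the maximum of $p(\cdot,t)$. Since $2\mu<\sqrt3<B(b)$, Lemma \ref{lem:adm}(iv) gives $Q(-b,s,2\mu)\ge0$ on $[-b,2\mu]$. Lemma \ref{lem:identity}, applied to $-p$, then shows that $I[p]\le0$ at the maximum point. So $\sup p$ does not increase.

If $|x-y|\le\tau t/4$, then by Lemma \ref{lem:round} the values $p(x,t)$ and $p(y,t)$ both lie in $[0,\infty)$ or both lie in $[-\tau/16,2/\tau]$. They span an admissible interval, by Lemma \ref{lem:adm}(iii). Theorem \ref{thm:curv} and (F2) complete the proof. \qed

\section{Global existence for Lipschitz initial data}\label{sec:lip}

By a \emph{classical solution} we mean a function $f\in C(\R\times[0,\infty))\cap C^1(\R\times(0,\infty))$ such that $f$, $f_x$ and $tf_{xx}$ belong to $L^\infty(\R\times(0,T))$ for every $T$, and \eqref{muskat} holds pointwise for $t>0$.

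\begin{thm}\label{thm:main}
There is a universal $\delta_0>0$ with the following property. Let $f_0\in W^{1,\infty}(\R)$ satisfy
$$
m-\delta_0\le f_0'\le M+\delta_0
$$
for some admissible interval $[m,M]$ containing $0$. Then \eqref{muskat} has a global classical solution with
$$
\|f(t)\|_{L^\infty}\le\|f_0\|_{L^\infty},\qquad\|f_x(t)\|_{L^\infty}\le\|f_0'\|_{L^\infty}+1,\qquad\|f_{xx}(t)\|_{L^\infty}\le K/t,
$$
where $K$ depends only on $\|f_0'\|_{L^\infty}$. Moreover:
\begin{itemize}
\item[(i)] If $m\le f_0'\le M$, then $m\le f_x\le M$.
\item[(ii)] If $f_0'$ is uniformly continuous, the classical solution is unique.
\item[(iii)] If $f_0\in H^3(\R)$, then $f\in C([0,\infty);H^3(\R))$.
\end{itemize}
The hypothesis holds in particular if $\|f_0'\|_{L^\infty}\le M_*+\delta_0$, or if $f_0'\ge-\delta_0$, or if $f_0'\le\delta_0$.
\end{thm}

The last sentence holds because $[-M_*,M_*]$, $[0,M]$ and $[-M,0]$ are admissible for every $M\ge0$. In the proof, $C$ may depend on the bounds in the definition of a classical solution.

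\subsection{Approximation of the initial data}

Let $L_0=B(\mu_0/2)$ and $2\delta_0=\min\{\mu_0/2,\delta_1(L_0)\}$. Suppose first that $f_0\in H^3$ satisfies the hypothesis with $2\delta_0$ in place of $\delta_0$. By Lemma \ref{lem:adm}(i), we may replace $[m,M]$ by its intersection with $[\inf f_0',\sup f_0']$. If $[m,M]\subset[-L_0,L_0]$, Theorem \ref{thm:beyond} applies. If $M>L_0$, then \eqref{adm} gives $m>-\mu_0/2$, and Theorem \ref{thm:onesided} applies. The case $m<-L_0$ is symmetric. So the strong solution is global and obeys the stated bounds. Together with (ii), this gives (iii).

For general $f_0$, let $f_0^n$ be a mollification at scale $1/n$ of $\chi(x/n)f_0(x)$, where $0\le\chi\le1$ is a smooth cutoff equal to $1$ near $0$. Since $f_0$ is bounded, $[\inf f_0',\sup f_0']$ contains $0$, and the slopes of $f_0^n$ lie within $o(1)$ of this interval. Let $f^n$ be the corresponding global strong solutions.

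Any classical solution satisfies $|\bar p_h-\bar p_{-h}|\le C\min\{|h|/t,\,1,\,1/|h|\}$. Pairing $h$ with $-h$ in \eqref{feq} and \eqref{peq}, we obtain absolutely convergent integrals and
\begin{equation}\label{log}
|f_t|+|v|\le C\log(e+1/t).
\end{equation}
For the $f^n$ these bounds are uniform in $n$. So a subsequence converges locally uniformly on $\R\times[0,\infty)$ to a function $f$. By the curvature bound, $f^n_x\to f_x$ locally uniformly for $t>0$. By dominated convergence, $f$ is a classical solution with the stated bounds. In the situation of (i), Theorem \ref{thm:beyond} shows that $f_x^n$ stays within $o(1)$ of $[m,M]$. This proves (i).

\subsection{Uniqueness}

We adapt arguments from \cite{CGSV,CNX}. Let $f_0'$ be uniformly continuous, and let $f$ be the solution just constructed. We claim that for each $\theta\in(0,\frac14)$ there is $r>0$ such that
\begin{equation}\label{uc}
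|p(x,t)-p(y,t)|\le5\theta\qquad\mbox{for }|x-y|\le r,\ t>0.
\end{equation}
It is enough to prove this for $f^n$, uniformly in $n$, and we drop the index. The initial slopes are uniformly equicontinuous. So there is a mollification $g$ of $p(\cdot,0)$, at a scale independent of $n$, with $\|p(\cdot,0)-g\|_{L^\infty}\le\theta$ and $\|g\|_{C^2}\le C_\theta$.

Let $\eta(t)=\|p(\cdot,t)-g\|_{L^\infty}$, and suppose that $0<\eta\le\frac12$. At a point where $p-g=\eta$ we have
$$
p_x=g',\qquad\bar p_h-p\le g'h/2+C_\theta h^2.
$$
By \eqref{two}, $k(p,\bar p_h)\ge0$ for $|h|\le1/C_\theta$. Also $|k(p,\bar p_h)-k(p,\bar p_{-h})|\le C\min\{|h|/t,1\}$. With \eqref{peq} and \eqref{log}, this gives $p_t\le C_\theta'\log(e+1/t)$ at that point. Points where $p-g=-\eta$ are symmetric. Hence $\eta\le2\theta$ on some interval $[0,t_\theta]$ independent of $n$, which gives \eqref{uc} there. For $t\ge t_\theta$ we use $|p_x|\le K/t_\theta$.

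Now let $\tilde f$ be another classical solution with the same data, and fix $T$. Put $w=\tilde f-f$, and let $s$ and $\tilde s$ be the slopes of the chords of $f$ and $\tilde f$ from $x$ to $x+h$. By \eqref{feq},
$$
w_t=-\tilde v\,w_x+PV\int_\R\frac{w(x+h)-w(x)}{h^2}\,\tilde k\,dh,\qquad\tilde k=\frac{1+ps+\tilde s(p-s)}{(1+s^2)(1+\tilde s^2)}.
$$
By \eqref{uc} there is $r>0$ such that $\tilde k\ge0$ for $|h|\le r$ and $0<t\le T$.

Fix $t_0\in(0,T)$ and $\lambda>0$. Suppose that $S=\sup_{\R\times[t_0,T]}e^{-\lambda t}|w|$ exceeds $e^{-\lambda t_0}\|w(t_0)\|_{L^\infty}$. The equation is linear in $w$, so we may assume that $S=\sup e^{-\lambda t}w$. For small $\ep$, the function $e^{-\lambda t}w-\ep\sqrt{1+x^2}$ attains its maximum at a time $t>t_0$. At that point
$$
e^{-\lambda t}|w_x|\le\ep,\qquad e^{-\lambda t}\big(w(x+h)-w(x)-hw_x(x)\big)\le\ep h^2.
$$
For $t\ge t_0$, the drift $\tilde v$ is bounded and $|\tilde k(h)-\tilde k(-h)|\le C_{t_0}|h|$. The equation therefore gives
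$$
\lambda e^{-\lambda t}w\le C_{t_0}\ep+CS/r.
$$
Letting $\ep\to0$, we get $\lambda\le C/r$, where $C$ does not depend on $t_0$. So for a larger $\lambda$ we have $\|w(t)\|_{L^\infty}\le e^{\lambda T}\|w(t_0)\|_{L^\infty}$ on $[t_0,T]$. By \eqref{log}, the right side tends to zero as $t_0\to0$. Hence $\tilde f=f$. \qed

\begin{thebibliography}{99}

\bibitem{AMW} H. Abels, B.-V. Matioc and C. Walker. Well-posedness of the gravity-driven Muskat problem in the critical Besov space $B^{1+1/p}_{p,1}(\R)$. arXiv:2612.15014.

\bibitem{AN} T. Alazard and Q.-H. Nguyen. Endpoint Sobolev theory for the Muskat equation. \emph{Comm. Math. Phys.} 397 (2023), 1043--1102.

\bibitem{Cam} S. Cameron. Global well-posedness for the two-dimensional Muskat problem with slope less than 1. \emph{Anal. PDE} 12 (2019), 997--1022.

\bibitem{CCHNX} S. Cameron, K. Chen, R. Hu, Q.-H. Nguyen and Y. Xu. The Muskat problem with a large slope. \emph{J. Funct. Anal.} 290 (2026), 111257.

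\bibitem{CCFGL} \'A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo and M. L\'opez-Fern\'andez. Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.} 175 (2012), 909--948.

\bibitem{CNX} K. Chen, Q.-H. Nguyen and Y. Xu. The Muskat problem with $C^1$ data. \emph{Trans. Amer. Math. Soc.} 375 (2022), 3039--3060.

\bibitem{CCGRS} P. Constantin, D. C\'ordoba, F. Gancedo, L. Rodr\'iguez-Piazza and R. M. Strain. On the Muskat problem: global in time results in 2D and 3D. \emph{Amer. J. Math.} 138 (2016), 1455--1494.

\bibitem{CCGS} P. Constantin, D. C\'ordoba, F. Gancedo and R. M. Strain. On the global existence for the Muskat problem. \emph{J. Eur. Math. Soc.} 15 (2013), 201--227.

\bibitem{CGSV} P. Constantin, F. Gancedo, R. Shvydkoy and V. Vicol. Global regularity for 2D Muskat equations with finite slope. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017), 1041--1074.

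\bibitem{CG07} D. C\'ordoba and F. Gancedo. Contour dynamics of incompressible 3-D fluids in a porous medium with different densities. \emph{Comm. Math. Phys.} 273 (2007), 445--471.

\bibitem{CG09} D. C\'ordoba and F. Gancedo. A maximum principle for the Muskat problem for fluids with different densities. \emph{Comm. Math. Phys.} 286 (2009), 681--696.

\bibitem{CL} D. C\'ordoba and O. Lazar. Global well-posedness for the 2D stable Muskat problem in $H^{3/2}$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021), 1315--1351.

\bibitem{DLL} F. Deng, Z. Lei and F. Lin. On the two-dimensional Muskat problem with monotone large initial data. \emph{Comm. Pure Appl. Math.} 70 (2017), 1115--1145.

\bibitem{KNV} A. Kiselev, F. Nazarov and A. Volberg. Global well-posedness for the critical 2D dissipative quasi-geostrophic equation. \emph{Invent. Math.} 167 (2007), 445--453.

\end{thebibliography}
\end{document}
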